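\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,enumerate}

\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Ga}{\Gamma}
\newcommand{\rt}{\rightarrow}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\lin}{\operatorname{lin}}
\newcommand{\ld}{\operatorname{ld}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\md}{\operatorname{mod}}
\newcommand{\proj}{\operatorname{proj}}
\newcommand{\thick}{\operatorname{thick}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\projdim}{\operatorname{projdim}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{\mathbf{R}Hom}}
\newcommand{\cHom}{\mathcal{H}om}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
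\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}

\theoremstyle{definition}
\newtheorem{para}[theorem]{}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title[On a question of Herzog and Iyengar]{On a question of Herzog and Iyengar about linearity defect}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 13D02, 16S37; Secondary 13D09, 13H10, 16E45}
\keywords{linearity defect, Koszul algebra, Tate resolution, trace, complete intersection}

\begin{abstract}
In this paper we answer a question raised by Herzog and Iyengar in 2005. We show that if the residue field $k$ of a commutative Noetherian local ring $(A,\m)$ has finite linearity defect, then the associated graded ring of $A$ is a Koszul algebra. More precisely, if the linear part of the minimal resolution of $k$ is exact in any $s$ consecutive positive degrees, then it is exact in degrees $1,\ldots,s$. In contrast, Fr\"oberg's identity between the Poincar\'e series and the Hilbert series of $A$ does not force the associated graded ring to be Koszul, even when $\m^4=0$. We also show that $A$ is a complete intersection if every non-zero module of finite length builds a non-zero perfect complex.
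\end{abstract}
\maketitle

\section{introduction}
Let $R$ be a standard graded commutative algebra over a field $k$. Avramov and Eisenbud proved that if $R$ is Koszul then every finitely generated graded $R$-module has finite regularity, see \cite{AE}. They conjectured a strong converse, which Avramov and Peeva proved: if $k$ has finite regularity over $R$ then $R$ is Koszul, see \cite{AP}. Regularity is not available over a local ring. Herzog and Iyengar \cite{HI} introduced the linearity defect in its place and asked whether the converse persists. The main purpose of this paper is to show that it does.

From now on $(A,\m,k)$ denotes a commutative Noetherian local ring and $G=\gr_\m A$ its associated graded ring. Complexes are indexed homologically, and non-positive powers of an ideal mean the unit ideal. Let $F$ be the minimal free resolution of a finitely generated $A$-module $M$. As $\partial F\subseteq \m F$, the formula
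\[
(\Fc^pF)_i=\m^{p-i}F_i
\]
defines a descending chain of subcomplexes of $F$. The \emph{linear part} of $F$ and the \emph{linearity defect} of $M$ are
\[
\lin F=\bigoplus_{p\geq 0}\Fc^pF/\Fc^{p+1}F \quad\text{and}\quad \ld_A M=\sup\{i\mid H_i(\lin F)\neq 0\}.
\]
Thus $\lin F$ is the complex of free $G$-modules obtained by replacing each entry in the matrices of $F$ by its class in $\m/\m^2$. It is known that $\ld_Ak=0$ exactly when $G$ is a Koszul algebra, see \cite[Section 1]{HI}.

\begin{question}[{Herzog and Iyengar, \cite[1.14]{HI}}]\label{question}
Does $\ld_Ak<\infty$ imply $\ld_Ak=0$?
\end{question}

For standard graded algebras a positive answer is deduced in \cite{HI} from the theorem of Avramov and Peeva. \c{S}ega \cite{Se} obtained a positive answer in several local cases, among them complete intersections with $G$ Cohen-Macaulay. Ahangari Maleki and Rossi \cite{AMR} treated rings of homogeneous type, and Ahangari Maleki \cite{AM} treated rings with $\m^4=0$. To our knowledge the general case has remained open. Our main result settles it with no hypothesis on the dimension, the depth or the characteristic.

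\begin{theorem}\label{main}
For every Noetherian local ring $(A,\m,k)$ the three statements below are equivalent.
\begin{enumerate}[\rm (i)]
\item $\gr_\m A$ is a Koszul algebra.
\item $\ld_Ak=0$.
\item $\ld_Ak<\infty$.
\end{enumerate}
\end{theorem}

We deduce this from a rigidity theorem, in which only finitely many homology modules are assumed to vanish.

\begin{theorem}\label{rigid}
Let $L$ be the linear part of the minimal free resolution of $k$ over $A$, and let $n,s\geq 1$. Suppose $H_i(L)=0$ for $n\leq i<n+s$. Then $H_i(L)=0$ for $1\leq i\leq s$. Furthermore $\gr_\m A$ is defined by quadrics.
\end{theorem}

\begin{remark}
Taking $s=1$ we see that if $\gr_\m A$ is not defined by quadrics then $H_i(L)\neq 0$ for \emph{every} $i\geq 0$. On the other hand no fixed value of $s$ forces $\gr_\m A$ to be Koszul. Indeed Roos \cite{R} constructed non-Koszul algebras over which the resolution of $k$ is linear for any prescribed number of steps.
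\end{remark}

Our approach has features in common with Puthenpurakal's work \cite{P} on Auslander-Reiten triangles. There Tate's DG algebra resolution of $k$ is given a multiplicative filtration, built one variable at a time, whose pieces have homology of finite length. A question on homotopies is then decided on a finite piece of the resolution, see \cite[Section 7 and 8.4]{P}. The duality for finite free complexes \cite[5.1]{P} is used there to produce a Serre functor. We carry a different filtration through Tate's construction. It identifies $L$ with $G\otimes^{\mathbf L}_\Ga k$, where $\Ga$ is the quadratic part of the minimal model of $A$. A gap in $H_*(L)$ then confines certain homotopies to a finite piece of the resolution of $G$ over $\Ga$, and on that piece the duality gives a trace. The decisive fact is that this piece has Euler characteristic one, which is invertible in every characteristic. The last step is an algebraic form of the transfer of Becker and Gottlieb \cite{BG}.

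Our next result concerns a second candidate for a characterization of the Koszul property. For a finitely generated $A$-module $M$ set
\[
P^A_M(t)=\sum_{i\geq 0}\dim_k\Tor^A_i(M,k)\,t^i \quad\text{and}\quad H_M(t)=\sum_{i\geq 0}\dim_k(\m^iM/\m^{i+1}M)\,t^i.
\]
One calls $A$ a \emph{Fr\"oberg ring} if $P^A_k(t)H_A(-t)=1$. This holds when $G$ is Koszul, and for standard graded algebras the converse is true. The converse for local rings is posed as a question in \cite[Section 5]{CDR}. We show that it fails, so this condition cannot be added to Theorem \ref{main}.

\begin{theorem}\label{froberg}
Over any field there is an Artinian Fr\"oberg ring $(A,\m)$ with Hilbert series $1+7t+9t^2+4t^3$ such that $\gr_\m A$ is not Koszul.
\end{theorem}

Our last result uses an ingredient of \cite{P}, namely that the category $K^b_f(\proj A)$ of perfect complexes with finite length homology has no proper non-zero thick subcategory. Write $\thick(X)$ for the smallest thick subcategory of $D^b(\md A)$ containing $X$. Dwyer, Greenlees and Iyengar \cite{DGI} proved that over a complete intersection $\thick(X)$ contains a non-zero perfect complex whenever $X\neq 0$. Pollitz \cite{Po} proved the converse. Briggs, Grifo and Pollitz \cite{BGP} asked whether it suffices to test modules, and showed that it does for a class of rings which includes the equipresented ones. We prove that it always does.

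\begin{theorem}\label{ci}
A Noetherian local ring $A$ is a complete intersection if and only if $\thick(M)$ contains a non-zero perfect complex for every non-zero $A$-module $M$ of finite length.
\end{theorem}

This also answers a question of Gheibi, Jorgensen and Takahashi \cite[3.12]{GJT} on quasi-projective dimension, see Corollary \ref{qpd}.

The paper is arranged as follows. Section two collects the facts on DG modules, traces and filtrations which are used later. In section three we construct the filtration of Tate's resolution. Theorems \ref{rigid} and \ref{main} are proved in section four. Section five contains the example for Theorem \ref{froberg}, and section six the proof of Theorem \ref{ci}.

\section{preliminaries}
All DG algebras in this paper live in non-negative degrees and are strictly skew-commutative. Our reference for them is \cite{Av}. The degree of a homogeneous element $u$ is written $|u|$.

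\begin{para}\label{semifree}
\emph{Semi-free modules:} Let $C$ be a DG algebra. A DG $C$-module $U$ is \emph{semi-free} if its underlying graded module has a basis of homogeneous elements of non-negative degree. The boundary of a basis element of degree $d$ involves only basis elements of smaller degree. So the basis elements of degree $<d$ span a DG submodule. These submodules filter $U$, and the successive quotients are direct sums of non-negative shifts of $C$. This has two standard consequences, see \cite[Section 1.3]{Av}.
\begin{enumerate}[\rm (1)]
\item The functors $-\otimes_CU$ and $\cHom_C(U,-)$ preserve quasi-isomorphisms.
\item If $H_j(N)=0$ for $j\leq s$ then $H_j(N\otimes_CU)=0$ for $j\leq s$.
\end{enumerate}
\end{para}

\begin{para}\label{tate}
\emph{Killing cycles:} Let $Z$ be a finite family of cycles of degree $n$ in $C$. Tate's extension
\[
C\langle Y\rangle=C\langle y_z\mid \partial y_z=z,\ z\in Z\rangle
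\]
is formed with exterior variables if $n$ is even and with divided power variables if $n$ is odd, see \cite{T} or \cite[Section 6.1]{Av}. It is semi-free over $C$ on the monomials in $Y$. We record two facts.
\begin{enumerate}[\rm (1)]
\item A quasi-isomorphism $\alpha\colon C\rt C'$ of DG algebras extends to a quasi-isomorphism $C\langle Y\rangle\rt C'\langle y_z\mid\partial y_z=\alpha(z)\rangle$.
\item Suppose $C$ is a DG algebra over a field $k$ whose underlying algebra is the free strictly skew-commutative algebra on a set containing $Z$. Then the projection $C\langle Y\rangle\rt C/(Z)$ is a quasi-isomorphism.
\end{enumerate}
The map in (1) is $\alpha\otimes_CC\langle Y\rangle$, so \ref{semifree}(1) applies. For (2), the augmentation $k[Z]\langle Y\rangle\rt k$ is a quasi-isomorphism, by inspection for one variable and by the K\"unneth formula in general. Now tensor it with $C$, which is semi-free over $k[Z]$.
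\end{para}

\begin{para}\label{trace}
\emph{Traces:} Let $U$ be a semi-free DG $C$-module with a \emph{finite} basis $v_1,\ldots,v_r$. We let $C$ act on the right by $uc=(-1)^{|u||c|}cu$. There are morphisms of DG $C$-modules
\[
\cHom_C(U,U)\xleftarrow{\ \Psi\ }U\otimes_C\cHom_C(U,C)\xrightarrow{\ e\ }C,
\]
given by $\Psi(u\otimes g)(w)=u\,g(w)$ and $e(u\otimes g)=(-1)^{|u||g|}g(u)$. As the basis is finite, $\Psi$ is bijective. So $\tr=e\circ\Psi^{-1}$ is $C$-linear and commutes with the differentials. If $v_1^*,\ldots,v_r^*$ is the dual basis then $1_U=\Psi(\sum_i v_i\otimes v_i^*)$. Hence
\begin{equation}\label{trace-id}
\tr(a\cdot 1_U)=\Big(\sum_{i=1}^r(-1)^{|v_i|}\Big)a\quad\text{for all } a\in C.
\end{equation}
\end{para}

The next lemma lets us pass from an associated graded complex back to the filtered complex.

\begin{lemma}\label{complete}
Let $(Q,\n)$ be a complete Noetherian local ring and let $U$ be a complex of finitely generated $Q$-modules. Let $U^0\supseteq U^1\supseteq\cdots$ be subcomplexes. Assume that for each $j$ there is an integer $c_j$ with $U^q_j\subseteq\n^{q-c_j}U_j$ for all $q$. Fix $i$ and $p$. If $H_i(U^q/U^{q+1})=0$ for all $q\geq p$ then $H_i(U^p)=0$.
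\end{lemma}
\begin{proof}
Let $z_p\in U^p_i$ be a cycle. By hypothesis we can write successively $z_q=\partial u_q+z_{q+1}$ for $q\geq p$, with $u_q\in U^q_{i+1}$ and with $z_{q+1}\in U^{q+1}_i$ a cycle. The series $u=\sum_{q\geq p}u_q$ converges $\n$-adically. Its sum lies in $U^p_{i+1}$, since submodules of $U_{i+1}$ are closed. As $z_q$ tends to zero we get $\partial u=z_p$.
\end{proof}

\section{A filtration of Tate's resolution}
In this section we express the linear part of the resolution of $k$ as a derived tensor product.

\begin{para}\label{setup}
Assume $A$ is complete. Write $A=Q/I$, where $(Q,\n)$ is a complete regular local ring and $I\subseteq\n^2$. Let $B$ be a \emph{minimal model} of $A$ over $Q$; it exists by \cite[Section 7.2]{Av}. This means the following.
\begin{enumerate}[\rm (1)]
\item $B=Q[X_1,X_2,\ldots]$ is a DG $Q$-algebra, where $X_i$ is a finite set of variables of degree $i$. They are exterior for odd $i$ and polynomial for even $i$.
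\item The map $Q\rt A$ extends to a quasi-isomorphism $B\rt A$ of DG algebras.
\item $\partial B\subseteq\M^2$, where $\M=\n\oplus B_{\geq 1}$.
\end{enumerate}
By the Leibniz rule $\partial(\M^j)\subseteq\M^{j+1}$ for all $j$.
\end{para}

\begin{para}\label{lin}
Let $U$ be a DG $B$-module with each $U_i$ finitely generated over $Q$ and with $U_i=0$ for $i<0$. We say $U$ is \emph{minimal} if $\partial U\subseteq\M U$. In this case $\partial(\M^jU)\subseteq\M^{j+1}U$. So we have subcomplexes $\Fc^pU$ and a complex $\lin U$ given by
\[
(\Fc^pU)_i=(\M^{p-i}U)_i\quad\text{and}\quad\lin U=\bigoplus_{p\geq0}\Fc^pU/\Fc^{p+1}U.
\]
We call $p$ the \emph{weight}; it is preserved by the differential of $\lin U$. If we forget the differential then $\lin U$ is $\bigoplus_j\M^jU/\M^{j+1}U$. The construction is functorial for morphisms of DG $B$-modules, and it takes DG algebras to DG algebras. A non-zero product of degree at most $i$ has at most $i$ factors of positive degree. Therefore
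\begin{equation}\label{adic}
(\Fc^pU)_i\subseteq\n^{p-2i}U_i.
\end{equation}
We will use the following cases.
\begin{enumerate}[\rm (1)]
\item Set $\Ga=\lin B$. It is a DG algebra over $k$ with underlying algebra $k[X_0,X_1,\ldots]$, where $X_0$ is a basis of $\n/\n^2$. The variables in $X_i$ have weight $i+1$, and their boundaries are quadratic forms in the variables. The part of $\Ga$ of weight zero is $k$. Let $\Ga_+$ be the ideal spanned by the elements of positive weight.
\item If $U$ is minimal and semi-free over $B$ then $\lin U$ is semi-free over $\Ga$ on the same basis.
\item The ideal $\M$ acts on complexes of $A$-modules through $\m$. So for a minimal free resolution over $A$ we recover the linear part defined in the introduction. In particular $\lin A=G$, placed in homological degree zero. The map $B\rt A$ induces a surjective morphism of DG algebras $\phi\colon\Ga\rt G$.
\end{enumerate}
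\end{para}

Parts (1) and (2) of the next theorem are standard, see \cite[Sections 6.3 and 7.2]{Av}. Part (3) is the one we need, and it is convenient to prove the three together.

\begin{theorem}\label{filtered}
(with notation as in \ref{setup} and \ref{lin}) There is a DG algebra $T=B\langle Y\rangle$, obtained by adjoining finitely many Tate variables in each positive degree, such that
\begin{enumerate}[\rm (1)]
\item $T$ is minimal as a DG $B$-module.
\item The augmentation $T\rt k$ is a quasi-isomorphism.
\item The induced map $\lin T\rt k$ is a quasi-isomorphism.
\end{enumerate}
\end{theorem}
\begin{proof}
For $n\geq1$ the ideal of $B$ generated by $\n,X_1,\ldots,X_{n-1}$ is stable under $\partial$. Let $B(n)$ be the quotient DG algebra. Both $B(n)$ and $\lin B(n)$ have underlying algebra $k[X_n,X_{n+1},\ldots]$. In both of them the elements of $X_n$ are cycles, because $\M B(n)$ is zero in degree $n-1$.

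We construct inductively extensions $T(n)=B\langle Y_1,\ldots,Y_n\rangle$, with $Y_i$ a finite set of variables of degree $i$. Let $\pi_n\colon T(n)\rt B(n)$ be the $B$-linear map which sends $1$ to $1$ and all other monomials in $Y_1,\ldots,Y_n$ to zero. We require:
\begin{enumerate}[\rm (a)]
\item $T(n)$ is minimal and $\pi_n$ is a morphism of DG algebras.
\item $\lin\pi_n$ is a quasi-isomorphism.
\end{enumerate}
These imply
\begin{enumerate}
\item[(c)] $\Fc^p\pi_n\colon\Fc^pT(n)\rt\Fc^pB(n)$ is a surjective quasi-isomorphism for all $p\geq 0$.
\end{enumerate}
Indeed, surjectivity holds as $\pi_n$ is surjective and $B$-linear. For the rest, filter $\cone(\pi_n)$ by the subcomplexes $\cone(\Fc^p\pi_n)$ and use (b), \eqref{adic} and Lemma \ref{complete}.

Let $T(1)$ be obtained from $B$ by killing a regular system of parameters of $Q$ which lifts $X_0$. Then (a) is clear. Also $\lin T(1)$ is obtained from $\Ga$ by killing $X_0$, and $\Ga/(X_0)=\lin B(1)$. So (b) holds by \ref{tate}(2).

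Suppose $T(n)$ has been constructed. Each $x\in X_n$ is a cycle of $\Fc^{n+1}B(n)$. A surjective quasi-isomorphism is surjective on cycles. So by (c) there is a cycle
\[
z_x\in(\Fc^{n+1}T(n))_n=(\M T(n))_n\quad\text{with}\quad\pi_n(z_x)=x.
\]
Set $T(n+1)=T(n)\langle y_x\mid\partial y_x=z_x,\ x\in X_n\rangle$. It is minimal because $z_x\in\M T(n)$. The image of $z_x$ in $B(n+1)$ is zero, so $\pi_{n+1}$ is a morphism of DG algebras. This proves (a).

The module $\M^jT(n+1)$ is the direct sum of copies of $\M^jT(n)$ indexed by the monomials in the $y_x$. Hence
\[
\lin T(n+1)=(\lin T(n))\langle y_x\mid\partial y_x=\overline{z}_x\rangle,
\]
where $\overline z_x$ is the class of $z_x$ modulo $\M^2T(n)$. We have $(\lin\pi_n)(\overline z_x)=x$. Thus $\lin\pi_{n+1}$ is the composite
\[
\lin T(n+1)\rt(\lin B(n))\langle y_x\mid\partial y_x=x\rangle\rt(\lin B(n))/(X_n)=\lin B(n+1).
\]
The first map is a quasi-isomorphism by \ref{tate}(1) and the second by \ref{tate}(2). This proves (b) and completes the induction.

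Set $T=\bigcup_nT(n)$. It is minimal. The complexes $T$ and $T(n)$ agree in degrees $\leq n$, and so do their linear parts. In degrees $<n$ both $B(n)$ and $\lin B(n)$ have homology $k$, placed in degree zero. So (2) follows from (c) with $p=0$, and (3) follows from (b).
\end{proof}

\begin{corollary}\label{tensor}
Let $F$ be the minimal free resolution of $k$ over $A$ and set $L=\lin F$. Then
\begin{enumerate}[\rm (1)]
\item $L\cong G\otimes_\Ga\lin T$.
\item $H_i(L)$ is a finite dimensional $k$-vector space for every $i$.
\end{enumerate}
\end{corollary}
\begin{proof}
(1) As $T$ is semi-free over $B$, the map $T\rt A\otimes_BT$ is a quasi-isomorphism. By \ref{filtered}(1) and (2), the complex $A\otimes_BT$ is a minimal free resolution of $k$. So we may take $F=A\otimes_BT$. The $\Ga$-linear chain map $\lin T\rt L$ induces a $G$-linear chain map $G\otimes_\Ga\lin T\rt L$. Both sides are free over $G$ on the monomials in $Y$, and the map matches these bases.

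(2) By (1), $L$ is a DG $G$-algebra. We have $H_0(L)=k$. So the finitely generated $G$-module $H_i(L)$ is annihilated by the irrelevant maximal ideal of $G$.
\end{proof}

\section{Proof of Theorems \ref{rigid} and \ref{main}}
Neither $G$ nor $L$ changes when $A$ is replaced by its completion. So in this section we assume $A$ is complete and keep the notation of section three. Both theorems follow from the next result.

\begin{proposition}\label{split}
Let $n,s\geq1$ and suppose $H_i(L)=0$ for $n\leq i<n+s$. Then $H_j(\phi)\colon H_j(\Ga)\rt H_j(G)$ is injective for $0\leq j\leq s-1$.
\end{proposition}

Its proof rests on two lemmas. The first computes an Euler characteristic. For a complex $U$ in non-negative degrees whose homology modules have finite length, put
\[
\chi_{<n}(U)=\sum_{i=0}^{n-1}(-1)^i\ell(H_i(U)).
\]

\begin{lemma}\label{euler}
If $H_n(L)=0$ for some $n\geq1$ then $\chi_{<n}(L)=1$.
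\end{lemma}
\begin{proof}
Set $L^p=\Fc^pF/\Fc^{p+1}F$ and $E^p=F/\Fc^pF$. These are bounded complexes of modules of finite length, and $E^0=0$. There are exact sequences
\[
0\rt L^p\rt E^{p+1}\rt E^p\rt0.
\]
As $L=\bigoplus_pL^p$ we have $H_n(L^p)=0$ for all $p$. By induction $H_n(E^p)=0$ for all $p$. So the long exact sequence in homology yields an exact sequence
\[
0\rt H_{n-1}(L^p)\rt H_{n-1}(E^{p+1})\rt H_{n-1}(E^p)\rt\cdots\rt H_0(E^p)\rt0.
\]
It follows that $\chi_{<n}(E^p)=\sum_{q<p}\chi_{<n}(L^q)$.

By \ref{tensor}(2) we can choose $p$ such that $H_i(L^q)=0$ for all $i\leq n$ and all $q\geq p$. For this $p$ we have $\chi_{<n}(E^p)=\chi_{<n}(L)$. By Lemma \ref{complete} we also have $H_i(\Fc^pF)=0$ for $i\leq n$. So $H_i(E^p)\cong H_i(F)$ for $i\leq n$. Since $F$ resolves $k$ we get $\chi_{<n}(E^p)=1$.
\end{proof}

\begin{lemma}\label{resolution}
There is a quasi-isomorphism $\epsilon\colon W\rt G$ of DG $\Ga$-modules, where $W$ is semi-free and has exactly $\dim_kH_i(L)$ basis elements of degree $i$ for each $i$.
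\end{lemma}
\begin{proof}
We build weight graded semi-free modules $0=W^0\subseteq W^1\subseteq\cdots$ and compatible weight preserving morphisms $\epsilon^p\colon W^p\rt G$. We require that the basis elements of $W^p$ have weight $<p$ and that $\cone(\epsilon^p)$ is exact in weights $<p$.

Given $W^p$, choose a homogeneous $k$-basis for the homology of $\cone(\epsilon^p)$ in weight $p$. A basis class of degree $i\geq 0$ is represented by a cycle $w\in W^p_{i-1}$ together with an element $g\in G$ of homological degree $i$, both of weight $p$. For each such class adjoin a basis element $v$ of degree $i$ and weight $p$, with $\partial v=w$ and $\epsilon^{p+1}(v)=g$. The part of $\Ga$ of weight zero is $k$. So this changes nothing in weights $<p$, and it makes the cone exact in weight $p$. Note that $w\in\Ga_+W^p$, as $w$ has weight $p$.

Set $W=\bigcup_pW^p$. Then $\epsilon\colon W\rt G$ is a quasi-isomorphism and $k\otimes_\Ga W$ has zero differential. By \ref{filtered}(3), \ref{semifree}(1) and \ref{tensor}(1) we have quasi-isomorphisms
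\[
k\otimes_\Ga W\longleftarrow(\lin T)\otimes_\Ga W\longrightarrow(\lin T)\otimes_\Ga G\cong L.
\]
So $(k\otimes_\Ga W)_i\cong H_i(L)$, which gives the number of basis elements.
\end{proof}

\begin{proof}[Proof of Proposition \ref{split}]
Take $W$ as in Lemma \ref{resolution}. Let $U\subseteq W$ be the DG submodule spanned by the basis elements of degree $<n$. By \ref{tensor}(2) its basis is finite. By Lemma \ref{euler} and \eqref{trace-id} we have
\begin{equation}\label{one}
\tr(a\cdot1_U)=a\quad\text{for all } a\in\Ga.
\end{equation}
By hypothesis $W$ has no basis elements in degrees $n,\ldots,n+s-1$. Therefore
\begin{equation}\label{gap}
U_i=W_i\quad\text{for } i\leq n+s-1.
\end{equation}

Let $0\leq j\leq s-1$, and let $a\in\Ga_j$ be a cycle whose class lies in the kernel of $H_j(\phi)$. The differential of $G$ is zero, so $\phi(a)=0$. Multiplication by $a$ is a cycle of degree $j$ in $\cHom_\Ga(U,W)$. Its image in $\cHom_\Ga(U,G)$ is zero, because $\epsilon(au)=\phi(a)\epsilon(u)$. By \ref{semifree}(1) the map $\cHom_\Ga(U,\epsilon)$ is a quasi-isomorphism. So multiplication by $a$ is the boundary of some $h\in\cHom_\Ga(U,W)$ of degree $j+1$.

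Let $v$ be a basis element of $U$. Then
\[
|h(v)|\leq(n-1)+(j+1)\leq n+s-1.
\]
So $h(v)\in U$ by \eqref{gap}. As $h$ is $\Ga$-linear we get $h(U)\subseteq U$. Thus the equality $a\cdot1_U=\partial h$ holds in $\cHom_\Ga(U,U)$. Taking traces and using \eqref{one} we obtain
\[
a=\tr(\partial h)=\partial(\tr h).
\]
Hence $a$ is a boundary in $\Ga$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
The complex $G$ is concentrated in degree zero and $\phi$ is surjective. So $H_j(\phi)$ is surjective for all $j$. By Proposition \ref{split} it is injective for $j\leq s-1$. Hence $H_j(\cone(\phi))=0$ for $j\leq s$. By \ref{semifree}(2) the same vanishing holds for $\cone(\phi)\otimes_\Ga\lin T$. By \ref{tensor}(1) this is the cone of the map $\lin T\rt L$. So $H_j(\lin T)\rt H_j(L)$ is surjective for $j\leq s$. Now \ref{filtered}(3) gives $H_j(L)=0$ for $1\leq j\leq s$.

The case $j=0$ of Proposition \ref{split} shows that $G\cong H_0(\Ga)=k[X_0]/(\partial X_1)$. By \ref{lin}(1) the elements of $\partial X_1\subseteq k[X_0]$ are quadratic forms.
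\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The equivalence of (i) and (ii) is in \cite[Section 1]{HI}, and (ii) trivially implies (iii). Assume (iii) and set $n=\ld_Ak+1$. The hypothesis of Theorem \ref{rigid} then holds for every $s\geq1$. So $H_i(L)=0$ for all $i\geq1$, which is (ii).
\end{proof}

\section{Proof of Theorem \ref{froberg}}
The example is a trivial extension by the sum of two modules. Each of them violates the module form of Fr\"oberg's identity, and the two errors cancel.

\begin{para}\label{example}
Let $k$ be a field. Set $C=k[x,y,z]/(x^2,y^2,z^2)$ and let $\n$ be its maximal ideal. Then $H_C(t)=(1+t)^3$ and $P^C_k(t)=(1-t)^{-3}$. Put $C'=C/(z)$ and $D=C/(y,z)$. Define
\[
M_1=\frac{C'e_1\oplus C'e_2}{(xe_1+ye_2)},\qquad M_2=\frac{De_3\oplus Ce_4}{(xe_3-yze_4)},\qquad M=M_1\oplus M_2.
\]
\end{para}

\begin{lemma}\label{series}
(with notation as in \ref{example}) We have
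\begin{enumerate}[\rm (1)]
\item $\gr_\n M\cong M_1\oplus k\oplus C/(xyz)$, and $H_M(t)=4+6t+3t^2$.
\item $(1-t)^3P^C_M(t)=H_M(-t)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The module $M_1$ is graded and generated in degree zero. The annihilator of $xe_1+ye_2$ in $C'$ is the socle $(xy)$. So there is an exact sequence
\[
0\rt k\rt C'\rt (C')^2\rt M_1\rt0.
\]
It gives $H_{M_1}(t)=2+3t$ and $P^{C'}_{M_1}(t)=2+t+t^2(1-t)^{-2}$. Since $C=C'\otimes_kk[z]/(z^2)$ and $zM_1=0$, we have $P^C_{M_1}(t)=(1-t)^{-1}P^{C'}_{M_1}(t)$. Thus
\[
(1-t)^3P^C_{M_1}(t)=2-3t+t^2+t^3.
\]

The annihilator of $xe_3-yze_4$ in $C$ is $(y,z)$. So there is an exact sequence
\[
0\rt D\xrightarrow{(x,\,-yz)}D\oplus C\rt M_2\rt0.
\]
The image of $D$ is spanned over $k$ by $xe_3-yze_4$ and $xyze_4$. Hence the submodule $Ce_4$ of $M_2$ is isomorphic to $C/(xyz)$ and has colength one. Also $\n e_3\subseteq\n^2e_4$, so $\n^jM_2=\n^je_4$ for $j\geq 1$. Therefore $\gr_\n M_2\cong k\oplus C/(xyz)$ and $H_{M_2}(t)=2+3t+3t^2$. This proves (1).

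Multiplication by $x$ on $D$ induces zero on $\Tor^C_*(D,k)$. The map $D\rt C$ also induces zero on $\Tor^C_*(-,k)$, as $C$ is free and the image lies in $\n$. So $P^C_{M_2}(t)=1+(1+t)P^C_D(t)$. Since $P^C_D(t)=(1-t)^{-2}$ we get
\[
(1-t)^3P^C_{M_2}(t)=2-3t+2t^2-t^3.
\]
Adding the two formulas gives $(1-t)^3P^C_M(t)=4-6t+3t^2$, which is (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{froberg}]
Let $A=C\ltimes M$ be the trivial extension. Its maximal ideal satisfies $\m^j=\n^j\oplus\n^{j-1}M$ for $j\geq1$. So $\gr_\m A=C\ltimes(\gr_\n M)(-1)$ and
\[
H_A(t)=(1+t)^3+tH_M(t)=1+7t+9t^2+4t^3.
\]
Gulliksen's formula \cite{G} for trivial extensions reads
\[
P^A_k(t)=\frac{P^C_k(t)}{1-tP^C_M(t)}.
\]
With Lemma \ref{series}(2) it yields
\[
P^A_k(t)^{-1}=(1-t)^3-tH_M(-t)=H_A(-t).
\]
Thus $A$ is a Fr\"oberg ring.

By Lemma \ref{series}(1), the algebra defined by the quadratic relations of $\gr_\m A$ is $C\ltimes(M_1\oplus k\oplus C)(-1)$. The element $xyze_4$ is non-zero in this algebra and zero in $\gr_\m A$. So $\gr_\m A$ is not defined by quadrics, and in particular it is not Koszul.
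\end{proof}

\section{Proof of Theorem \ref{ci}}
This section is independent of the preceding ones. As in \cite{Po} and \cite{BGP}, the obstruction comes from a cohomology operator of degree two. The test modules in \cite{BGP} are quotient rings of $A$. We use quotients of normalizations of curves instead, and we treat the equations of $A$ one at a time.

\begin{para}\label{operator}
We recall the operator. Let $R$ be a Noetherian local ring with residue field $k$, let $f$ be a non-zero divisor in its maximal ideal, and set $S=R/(f)$. The module $\Ext^i_R(S,k)$ is $k$ for $i=0,1$ and is zero otherwise. So in the derived category of $S$ there is a triangle
\[
k[-2]\xrightarrow{\vartheta}k\rt\RHom_R(S,k)\rt k[-1].
\]
For $X\in D^b(\md S)$ it induces, by adjunction, a natural long exact sequence
\begin{equation}\label{les}
\Ext^{i-1}_R(X,k)\rt\Ext^{i-2}_S(X,k)\xrightarrow{\vartheta}\Ext^i_S(X,k)\xrightarrow{\rho}\Ext^i_R(X,k),
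\end{equation}
in which $\rho$ is restriction of scalars.
\end{para}

\begin{lemma}\label{lift}
(with notation as in \ref{operator}) Let $V$ be a finitely generated $R$-module on which $f$ is a non-zero divisor, and set $M=V/fV$. Let $X$ belong to the thick subcategory of $D^b(\md S)$ generated by $M$. If $X$ is perfect over $R$ then $X$ is perfect over $S$.
\end{lemma}
\begin{proof}
We have $M\cong S\otimes^{\mathbf L}_RV$. So the composite
\[
\Ext^i_S(M,k)\xrightarrow{\rho}\Ext^i_R(M,k)\rt\Ext^i_R(V,k)
\]
is the adjunction isomorphism. Thus $\rho$ is injective, and $\vartheta$ acts as zero on $\Ext^*_S(M,k)$. The complexes $Z$ such that some power of $\vartheta$ annihilates $\Ext^*_S(Z,k)$ form a thick subcategory. So some power of $\vartheta$ annihilates $\Ext^*_S(X,k)$. As $X$ is perfect over $R$, the sequence \eqref{les} shows that $\vartheta$ is injective on $\Ext^i_S(X,k)$ for $i\gg0$. It follows that $\Ext^i_S(X,k)=0$ for $i\gg0$.
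\end{proof}

\begin{proof}[Proof of Theorem \ref{ci}]
The ``only if'' part is contained in \cite[Theorem 9.4]{DGI}. For the converse, assume that $\thick(M)$ contains a non-zero perfect complex for every non-zero module $M$ of finite length. The rings $A$ and $\widehat A$ have the same modules of finite length, and $\widehat A$ is faithfully flat over $A$. So the hypothesis passes to $\widehat A$. We may therefore assume $A=Q/I$ with $Q$ a complete regular local ring.

Consider the $Q$-regular sequences $f_1,\ldots,f_c$ in $I$ such that $A$ has finite projective dimension over $R=Q/(f_1,\ldots,f_c)$. The empty sequence is one of them. Choose such a sequence with $c$ maximal and set $J=IR$. It suffices to show $J=0$. Suppose not.

\emph{Step 1: The test module.} The non-zero ideal $J$ has a finite free resolution over $R$. So it contains a non-zero divisor $g$, see \cite[1.4.7]{BH}. Extend $g$ to a system of parameters $g,g_2,\ldots,g_d$ of $R$. Choose a prime $\p\supseteq(g_2,\ldots,g_d)$ with $\dim R/\p=1$. Then $g\notin\p$. As $R$ is complete, the normalization $V$ of $R/\p$ is a discrete valuation ring which is finitely generated as an $R$-module. Let $\m_V$ be its maximal ideal.

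Since $JV\neq0$, the ideal $J'=\{a\in J\mid aV\subseteq J\m_V\}$ is properly contained in $J$. By prime avoidance there is $f\in J$ which lies neither in $J'$ nor in any associated prime of $R$. Then $fV=JV$, and $f$ is a non-zero divisor on both $R$ and $V$. So
\[
M=V/fV=V/JV
\]
is a non-zero $A$-module of finite length. Set $S=R/(f)$; note that $A$ is a quotient of $S$.

\emph{Step 2: We show $\projdim_SA<\infty$.} By hypothesis $\thick(M)$ contains a non-zero perfect complex $X$ of $A$-modules. Its homology has finite length, so $X\in K^b_f(\proj A)$. As $\projdim_RA<\infty$, the complex $X$ is perfect over $R$. After restriction of scalars $X$ lies in the thick subcategory of $D^b(\md S)$ generated by $M$. By Lemma \ref{lift} it is perfect over $S$.

Thus the objects of $K^b_f(\proj A)$ which are perfect over $S$ form a non-zero thick subcategory. By the theorem of Hopkins and Neeman \cite[Lemma 1.2]{N}, the only such subcategory is $K^b_f(\proj A)$ itself. Let $K$ be the Koszul complex over $S$ on a set of generators of its maximal ideal. Then $K\otimes_SA$ lies in $K^b_f(\proj A)$, and so it is perfect over $S$. Now
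\[
k\otimes^{\mathbf L}_S(K\otimes_SA)\cong(k\otimes_SK)\otimes_k(k\otimes^{\mathbf L}_SA),
\]
and $k\otimes_SK$ is non-zero with zero differential. Hence $\Tor^S_i(k,A)=0$ for $i\gg0$.

A lift of $f$ to $I$ therefore extends $f_1,\ldots,f_c$ to a longer sequence of the same kind. This contradicts the choice of $c$. So $J=0$, and $A=R$ is a complete intersection.
\end{proof}

Following \cite{GJT}, a non-zero module $M$ has \emph{finite quasi-projective dimension} if there is a non-exact bounded complex of projective modules each of whose homology modules is a finite direct sum of copies of $M$.

\begin{corollary}\label{qpd}
If every non-zero $A$-module of finite length has finite quasi-projective dimension then $A$ is a complete intersection.
\end{corollary}
\begin{proof}
Let $M\neq 0$ have finite length. A complex as in the definition is a bounded complex of projective modules with finitely generated homology, so it is perfect. It is non-zero in $D^b(\md A)$. It lies in $\thick(M)$ because its homology modules do. Now apply Theorem \ref{ci}.
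\end{proof}

\begin{remark}
The converse of Corollary \ref{qpd} follows from a recent theorem of Dey, Ferraro and Gheibi \cite{DFG}: every finitely generated module of finite complete intersection dimension has finite quasi-projective dimension.
\end{remark}

\end{document}
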